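\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title{Examples of Fourier algebras without approximate units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\varphi}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\begin{document}
\begin{abstract}
We construct an element of the Fourier algebra of $\SL(3,\IZ)\ltimes\IZ^3$ which
does not lie in the closure of its own multiples. This answers in the negative a
question going back to Eymard (1964), and shows that spectral synthesis fails in
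the discrete groups $\SL(n,\IZ)$, $n\geq4$. As a consequence, the spectral
theorem for bimodules over a Cartan subalgebra is false in general.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a locally compact group and $\cA G$ its Fourier algebra. Several
approximation properties of $G$ measure how close $\cA G$ comes to having a unit.
Amenability asks for a bounded approximate identity. Weak amenability (\cite{ch})
asks for one that is bounded in the Herz--Schur norm. The approximation property
of Haagerup--Kraus (\cite{hk}) still provides an approximate identity, possibly
unbounded. The last and weakest condition on this list is the existence of
\emph{approximate units}:
\[\tag{$\ast$}\label{star}
u\in\overline{u\cdot\cA G}\quad\mbox{for every }u\in\cA G.
\]
Haagerup (\cite{haagerup}) showed that simple Lie groups of higher rank with
finite center are not weakly amenable, and Ozawa (\cite{ozawa}) found a general
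obstruction to weak amenability in the amenable normal subgroups of $G$.
Lafforgue--de la Salle (\cite{ls}) showed that $\SL(3,\IZ)$ does not even have
the approximation property. None of these results decides (\ref{star}). The
question whether (\ref{star}) holds for every group goes back to the paper in
which Eymard introduced $\cA G$ (\cite{eymard}; see also \cite{kl,klbook}), and as
far as we know it has remained open. For a discrete group, (\ref{star}) is
equivalent to every subset being a set of spectral synthesis. In this paper we
give a counterexample. We write $\hat T(g)$ for the Fourier coefficients of an
element $T$ of the reduced group C$^*$-algebra $C^*_\lambda G$.

\begin{thmA}\label{thmA}
Let $G=\SL(3,\IZ)\ltimes\IZ^3$. There are $T\in C^*_\lambda G$ and $u\in\cA G$
such that
\[
\hat T(g)u(g)=0\mbox{ for every }g\in G,\quad\mbox{and yet}\quad\ip{T,u}\neq0.
\]
Consequently, {\rm(\ref{star})} fails for every locally compact group which
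contains $G$ as a closed subgroup, in particular for $\SL(n,\IZ)$ and
$\SL(n,\IR)$ with $n\geq4$.
\end{thmA}

The Fourier algebras of these groups therefore have no approximate identity of
any kind. The support $Z$ of $\hat T$ is not a set of synthesis: $u$ vanishes on
$Z$, but it is not a limit of finitely supported functions that vanish on $Z$.
Dually, $T$ is not in the weak$^*$ closed linear span of $\{\lambda(g):g\in Z\}$,
so no summation method recovers $T$ from its Fourier series. A failure of
synthesis for \emph{operator-valued} coefficients, constrained to lie in a given
subspace, is known from \cite{ls}; see the discussion in \cite{dls}. The point of
Theorem~\ref{thmA} is that the coefficients are scalars and the only constraint
is their support. Our method does not decide whether $\SL(3,\IZ)$ itself
satisfies (\ref{star}).

Theorem~\ref{thmA} has a consequence for von Neumann algebras. The spectral
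theorem for bimodules of Muhly--Saito--Solel (\cite{mss}) asserts that a weak$^*$
closed bimodule over a Cartan subalgebra consists of all operators supported on
some Borel subset of the associated equivalence relation. Its proof has a gap.
Cameron--Pitts--Zarikian (\cite{cpz}) discuss this, prove a version for the Bures
topology, and leave the original statement open.

\begin{thmA}\label{thmB}
Let $\G$ be a countable group containing $\SL(3,\IZ)\ltimes\IZ^3$, and let
$\G\curvearrowright X$ be a free ergodic probability-measure-preserving action.
Then $M=L^\infty(X)\rtimes\G$ contains a weak$^*$ closed $L^\infty(X)$-bimodule
which is not $\|\cdot\|_2$-closed in $M$. In particular, the spectral theorem for
bimodules fails for the Cartan subalgebra $L^\infty(X)\subset M$.
\end{thmA}

The proof of Theorem~\ref{thmA} has two parts. In Section~\ref{sec:chain} we
construct probability measures $\mu_k$ which escape to infinity, and whose
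successive differences are small in operator norm on cosets of amenable
subgroups. The use of Heisenberg subgroups for this purpose is due to Lafforgue
(\cite{lafforgue,ls}), and our way of moving through the six root subgroups of
$\SL(3,\IZ)$ is adapted from Oppenheim (\cite{oppenheim}). We arrange in addition
that $\mu_k$ is spread very widely along the normal subgroup $\IZ^3$. The new step
is in Section~\ref{sec:a}. There we use the room in $\IZ^3$ to build many nearly
independent sign functions. The function $u$ is a weighted sum of these signs,
and $T$ lives where the sum happens to vanish. The pairing $\ip{T,u}$ is computed
by a telescoping argument in the spirit of Enflo (\cite{enflo}).

\section{Preliminary on Fourier algebras}\label{sec:prelim}
In this section $G$ is a discrete group. The Fourier algebra $\cA G$ consists of
the coefficients of the left regular representation $\lambda$. It is the predual
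of the group von Neumann algebra $\cL G$, with
$\ip{\lambda(f),u}=\sum_g f(g)u(g)$ for $f\in\ell_1G$. We denote its norm by
$\|\cdot\|_{\cA}$. This norm is invariant under translations on both sides, and
finitely supported functions are dense. For a subgroup $K$, extension by zero is
an isometry $\cA K\to\cA G$. For $f\in\ell_1G$ we write
$\|f\|:=\|\lambda(f)\|\le\|f\|_1$ and $f^*(g)=\overline{f(g^{-1})}$. Convolution is
denoted by $*$, and juxtaposition of functions is the pointwise product.

For an odd prime $q$, let $h_q\colon\IZ\to\{\pm1\}$ be the $q$-periodic function
which is $1$ on $[0,q/2)$ and $-1$ on $(q/2,q)$. Its mean is $1/q$.

\begin{lem}\label{lem:norms}
Let $K\le G$ be an amenable subgroup and $F\subset K$ a finite set. There is a
finitely supported function $w$ on $K$ such that $w=1$ on $F$ and
\[
\|w\,(\theta\circ\chi)\|_{\cA}\le2\|\theta\|_{\cA\IZ}
\]
for every homomorphism $\chi\colon K\to\IZ$ and every $\theta\in\cA\IZ$.
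Moreover, if $I\subset\IZ$ is an interval with $|I|\geq2$ and $R$ is a residue
class, then $\|1_I\|_{\cA\IZ}=O(\log|I|)$ and
$\|1_I1_Rh_q\|_{\cA\IZ}=O(\log|I|\log q)$.
\end{lem}
\begin{proof}
Take a finite set $\Phi\subset K$ with $|F\Phi|\le4|\Phi|$ and put
$w(g)=|\Phi|^{-1}\ip{\lambda(g)1_\Phi,1_{F\Phi}}$. Then $w=1$ on $F$ and
$\|w\|_{\cA}\le2$. Multiplication by a character of $K$ is isometric on $\cA K$,
and $\theta\circ\chi$ is an integral of characters against a measure of mass
$\|\theta\|_{\cA\IZ}$. This gives the first assertion. The function $1_R$ is an
average of multiples of characters by scalars of modulus one. The remaining
estimates are those for the Dirichlet kernels on $\IZ$ and on $\IZ/q\IZ$.
\end{proof}

We will use the Cotlar--Stein lemma (\cite{stein}, Chapter VII) in the following
form. If $f_1,\ldots,f_n\in\ell_1G$ satisfy $\|f_a^**f_b\|\le\delta$ and
$\|f_a*f_b^*\|\le\delta$ whenever $a\neq b$, then
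\begin{equation}\label{eq:cs}
\|f_1+\cdots+f_n\|\le\max_a\|f_a\|+n\delta^{1/2}.
\end{equation}

For an integer $d\geq0$ and $x\in G$, we put
\[
I(d)=\IZ\cap[2^d,2^{d+1})\quad\mbox{and}\quad
x^{[d]}=2^{-d}\sum_{s\in I(d)}\delta_{x^s}.
\]
The next lemma is a Hilbert space form of an estimate in \cite{oppenheim}. We
include a proof.

\begin{lem}\label{lem:heis}
Let $x,y,z\in G$ be such that $[x,y]=z^{\pm1}$ and $z$ commutes with $x$ and $y$.
If $a,b\geq r\geq2$ and $r\le d,d'\le a+b-r$, then
\[
\|x^{[a]}*(z^{[d]}-z^{[d']})*y^{[b]}\|=O(2^{-r/8}),
\]
with an absolute implied constant.
\end{lem}
\begin{proof}
It suffices to estimate the norm in an irreducible unitary representation $U$ of
the group generated by $x$ and $y$. Write $U(z)=e^{2\pi i\theta}$ with
$|\theta|\le1/2$, and put $D_d(\phi)=2^{-d}\sum_{s\in I(d)}e^{2\pi is\phi}$. Then
\[
|D_d(\phi)|\le\bigl(2^{d+1}\dist(\phi,\IZ)\bigr)^{-1}
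\quad\mbox{and}\quad|D_d(\phi)-1|\le2^{d+2}\pi|\phi|.
\]
Hence the scalar $D_d(\theta)-D_{d'}(\theta)$ is $O(2^{-r/2})$ unless
\[
2^{r/2-a-b}\le|\theta|\le2^{-r/2}.
\]
For $\theta$ in this range we show that $X=U(x^{[a]})$ and $Y=U(y^{[b]})$ satisfy
$\|XY\|^2=O(2^{-r/4})$. Conjugation by $U(y^t)$ multiplies $U(x)$ by
$e^{\pm2\pi it\theta}$. By functional calculus,
\[
\|XU(y^t)X^*\|\le\sup_\phi|D_a(\phi)D_a(\phi\pm t\theta)|
\le\bigl(2^a\dist(t\theta,\IZ)\bigr)^{-1}.
\]
This is at most $2^{-r/4}$ unless $\dist(t\theta,\IZ)\le\delta:=2^{r/4-a}$, and it
is always true that $\|XU(y^t)X^*\|\le1$. Fix $s'\in I(b)$. As $s$ runs over
$I(b)$, the number $(s-s')\theta$ comes within $\delta$ of at most
$2^b|\theta|+2$ integers, and of each of them at most $2\delta/|\theta|+1$ times.
The proportion of such $s$ is thus at most
\[
2\delta+|\theta|+4\delta2^{-b}|\theta|^{-1}+2^{1-b}=O(2^{-r/4}).
\]
Since $XYY^*X^*$ is the average of $XU(y^{s-s'})X^*$ over $s,s'\in I(b)$, the
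claim follows.
\end{proof}

\section{Construction of a chain of measures}\label{sec:chain}
From now on $V=\IZ^3$, with standard basis $v_1,v_2,v_3$, and
$G=\SL(3,\IZ)\ltimes V$. Let $N^+$ and $N^-$ be the groups of upper and lower
unipotent triangular matrices, and let $\Omega=N^+VN^-$. Every $g\in\Omega$ has a
unique expression $g=a\xi b$ with $a\in N^+$, $\xi\in V$ and $b\in N^-$. We write
$\xi(g)=(\xi_1(g),\xi_2(g),\xi_3(g))$ for its middle factor. Multiplication by
$\eta\in V$ on either side leaves $a$ and $b$ unchanged, and
\begin{equation}\label{eq:shift}
\xi(\eta g)=\xi(g)+a^{-1}\cdot\eta,\qquad\xi(g\eta)=\xi(g)+b\cdot\eta.
\end{equation}

\begin{prop}\label{prop:chain}
There are constants $c,C>0$, an integer $W\geq1$, and probability measures
$\mu_k$ on $\Omega$, defined for all large $k$, with the following properties.
\begin{enumerate}
\item $\mu_k$ is uniform on a finite set $S_k=A_kB_kA_k'$. The sets
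$A_k\subset N^+$ and $A'_k\subset N^-$ consist of matrices with entries bounded
by $2^{C\sqrt k}$, and $B_k=\prod_{i=1}^3I(e_{k,i})\subset V$ with
$ck^{3/2}\le e_{k,i}\le Ck^{3/2}$.
\item $e_{k,i}\neq e_{l,i}$ whenever $|k-l|>W$.
\item For each $k$ there are an index $i=i(k)$ with $e_{k,i}=e_{k+1,i}$, a
nilpotent subgroup $H\le\SL(3,\IZ)$, and a partition $\cP_k$ of $\Omega$ into
sets of the form $D=x(H\ltimes V)y$, which we call \emph{sheets}, such that:
\begin{itemize}
\item $g\mapsto\xi_i(xgy)$ is a homomorphism from $H\ltimes V$ to $\IZ$;
\item $\mu_k$ and $\mu_{k+1}$ charge the same sheets, say $m_k$ of them, and give
each of them mass $1/m_k$;
\item for every sheet $D$ and $t\in\IZ$, the set $D_t=D\cap\{\xi_i=t\}$ satisfies
\[
\|(\mu_{k+1}-\mu_k)1_{D_t}\|\le2^{-c\sqrt k}\mu_k(D_t).
\]
\end{itemize}
\end{enumerate}
\end{prop}
\begin{proof}
Let $E_{jl}$ denote the elementary matrices. We consider measures
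\[
\mu=x_1^{[d_1]}*x_2^{[d_2]}*x_3^{[d_3]}*\beta*x_4^{[d_4]}*x_5^{[d_5]}*x_6^{[d_6]},
\qquad\beta=v_1^{[e_1]}*v_2^{[e_2]}*v_3^{[e_3]},
\]
where $(x_1,x_2,x_3)$ is $(E_{12},E_{13},E_{23})$ or its reverse, and
$(x_4,x_5,x_6)$ is $(E_{21},E_{31},E_{32})$ or its reverse. Every element of
$\Omega$ is uniquely of the form
$x_1^{s_1}x_2^{s_2}x_3^{s_3}\,\xi\,x_4^{s_4}x_5^{s_5}x_6^{s_6}$, so $\mu$ is
uniform on a set of the shape required in (1). If neither triple is reversed, or
both are, then for $2\le p\le5$ the element $x_p$ commutes with $x_{p\pm1}$ and
$[x_{p-1},x_{p+1}]=x_p^{\pm1}$.

Given $r\geq2$, we describe three kinds of moves $\mu\to\mu'$. Each comes with an
index $i$, a group $H$ whose action on $V$ leaves the $i$-th coordinate
unchanged, and a partition into sheets. In each case $\xi_i(xgy)$ is the image of
$g$ under the homomorphism $\eta h\mapsto\eta_i$ of $H\ltimes V$. The exponent
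$e_i$ and the ranges of the coordinates that label the sheets are not changed.
So the first two items of (3) are clear. We check that the conditional measures
of $\mu$ and $\mu'$ on a charged set $D_t$ differ by $O(2^{-r/8})$ in operator
norm. Let $\beta_t$ denote $\beta$ conditioned on $\xi_i=t$.

\smallskip\noindent\emph{Move (a): change $d_p$, where $2\le p\le5$.}
We require that neither or both triples be reversed, that $d_{p\pm1}\geq r$, and
that the old and new values of $d_p$ lie in $[r,d_{p-1}+d_{p+1}-r]$. If
$p\in\{3,4\}$, we also require, before and after the move, that
\begin{equation}\label{eq:park}
e_j\geq e_l+d_q+r\quad\mbox{whenever $q\in\{2,3\}$ and $x_q=E_{jl}$}.
\end{equation}
Let $H$ be generated by $x_{p-1},x_p,x_{p+1}$. It is conjugate to $N^+$ by a
permutation matrix, so it leaves one coordinate unchanged; let $i$ be its index.
The sheets are obtained by fixing $s_q$ for all $q\notin\{p-1,p,p+1\}$. Up to
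translations on both sides, the conditional measure on $D_t$ is
$x_{p-1}^{[d_{p-1}]}*x_p^{[d_p]}*x_{p+1}^{[d_{p+1}]}$ with $\beta_t$ inserted at
some place. For $p=2,5$ this place is at one end, and Lemma~\ref{lem:heis}
applies. For $p=3,4$, we first move $\beta_t$ to the left end, across the factors
$x_q^{[d_q]}$ with $q\le3$. Such an $x_q=E_{jl}$ lies in $H$, so $j\neq i$.
Conjugation by $x_q^s$ with $s\in I(d_q)$ shifts $\xi_j$ by $s\xi_l$, which is at
most $4\cdot2^{e_j-r}$ by (\ref{eq:park}). So moving $\beta_t$ costs $O(2^{-r})$
in $\ell_1$-norm, and then Lemma~\ref{lem:heis} applies.

\smallskip\noindent\emph{Move (b): change $e_j$ using $x_q=E_{jl}$, where
$2\le q\le5$.}
We require that $d_q,e_l\geq r$ and that the old and new values of $e_j$ lie in
$[r,d_q+e_l-r]$. Let $H$ be generated by $x_q$, and let $i$ be the index
different from $j$ and $l$. The sheets are obtained by fixing all $s_p$ with
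$p\neq q$. Since $x_2$ commutes with $x_3$ and $x_4$ commutes with $x_5$, the
factor $x_q^{[d_q]}$ may be put next to $\beta$. The conditional measure on $D_t$
is then a two-sided translate of $x_q^{[d_q]}*v_j^{[e_j]}*v_l^{[e_l]}$, or of the
same product in the opposite order. Since $[x_q,v_l]=v_j$ and $v_j$ commutes with
$x_q$ and $v_l$, Lemma~\ref{lem:heis} applies.

\smallskip\noindent\emph{Move (c): reverse one triple, together with its
exponents.}
For the first triple we require $d_2\geq d_1+d_3+r$. We take $H=N^+$ and $i=3$,
and the sheets are obtained by fixing the factor in $N^-$. Since
\[
x_1^{s_1}x_2^{s_2}x_3^{s_3}=x_3^{s_3}x_2^{s_2\pm s_1s_3}x_1^{s_1}
\quad\mbox{and}\quad s_1s_3\le4\cdot2^{d_2-r},
\]
the conditional measures differ by $O(2^{-r})$ in $\ell_1$-norm. For the second
triple we require $d_5\geq d_4+d_6+r$ and take $H=N^-$ and $i=1$.

\smallskip
Now put $r_n=\lfloor\sqrt n\rfloor$ and $L_n=r_1+\cdots+r_{n-1}$. For $n\geq400$,
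let $\mu_{16n}$ be the measure in which neither triple is reversed and
\[
d=(4r,9r,4r,4r,9r,4r),\qquad e=(L+20r,\,L+10r,\,L),
\]
where $r=r_n$ and $L=L_n$. Write $r'=r_{n+1}\in\{r,r+1\}$ and $L'=L_{n+1}=L+r$.
The following sixteen moves lead from $\mu_{16n}$ to $\mu_{16n+16}$ and define the
measures in between. (Some of them change nothing when $r'=r$.)
\begin{itemize}
\item Six moves (a): set $d_3$ and then $d_4$ to $8r$; set $d_2$ and then $d_5$
to $9r'$; set $d_3$ and then $d_4$ to $4r'$.
\item Two moves (c): reverse both triples. Now $d=(4r',9r',4r,4r,9r',4r')$.
\item Two moves (a): set $d_3$ and then $d_4$ to $4r'$.
\item Two moves (c): reverse both triples again.
\item Four moves (b): set $e_3$ to $L+20r$ using $E_{31}$; set $e_1$ to $L'+20r'$
using $E_{13}$; set $e_2$ to $L'+10r'$ using $E_{23}$; set $e_3$ to $L'$ using
$E_{31}$.
\end{itemize}
All exponents are at least $r\geq20$. In every move (a) we have
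$d_{p-1}+d_{p+1}-r\geq11r$ and $d_p\le9r'\le11r$. Condition (\ref{eq:park}) holds
because $d_2\le9r'$, $d_3\le8r$ and $e_1-e_2=e_2-e_3=10r$. The moves (c) are
allowed because $9r'\geq8r'+r$. In the moves (b) we have $e_l\geq L+20r$ and
$d_q\geq4r$, while every $e_j$ that occurs lies in $[L,L+22r]$.

As $r_n$ is comparable to $\sqrt k$ and $L_n$ to $k^{3/2}$ for
$16n\le k<16n+16$, we obtain (1) and (3) for large $k$. Finally, (2) holds
because $L_{n+23}>L_n+22r_n$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec:a}
We keep the notation of Proposition~\ref{prop:chain}. Note that
$m_k=2^{O(\sqrt k)}$, that every sheet is invariant under multiplication by $V$
on both sides, and that under $\mu_k$ the vector $\xi$ is uniform on $B_k$ and
independent of the factors in $N^\pm$. We call a quantity \emph{negligible} if it
is $O(R^{-k})$ for every $R>1$, uniformly in all other choices. By
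(\ref{eq:shift}) and property (1),
\begin{equation}\label{eq:inv}
\|\delta_\eta*\mu_k-\mu_k\|_1+\|\mu_k*\delta_\eta-\mu_k\|_1
\le\|\eta\|_\infty\,2^{O(\sqrt k)-ck^{3/2}}\qquad(\eta\in V).
\end{equation}

We first define the sign functions. Fix a large $l_0$. For $l\geq l_0$ and
$s\in\{1,2,3,4\}$, choose primes $M_{l,s}$, all distinct, such that
\[
\frac{2^l}{l^5m_l}\le M_{l,s}\le\frac{2^{l+1}}{l^5m_l}.
\]
A \emph{cell of type $(l,s)$} is a pair $j=(D,R)$, where $D\in\cP_l$ is a sheet
which meets $S_k$ for some $k$ with $|k-l|\le W$, and $R$ is a residue class
modulo $M_{l,s}$. Cells of different types are regarded as different. There are
at most $2^{l+O(\sqrt l)}\le3^l$ cells for each $l$. To each cell $j$ of type
$(l,s)$ we assign a prime $q_j$, all distinct, such that
\[
2^{l^{5/4}}\le q_j\le2^{l^{5/4}+1}.
\]
Both choices are possible by the prime number theorem, once $l_0$ is large. We
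put
\[
\p_j=1_D\cdot\bigl((1_Rh_{q_j})\circ\xi_{i(l)}\bigr),\qquad
y_{l,s}=\sum_{j\text{ of type }(l,s)}\p_j,\qquad Y_l=\sum_{s=1}^4y_{l,s}.
\]
The function $y_{l,s}$ takes the values $\pm1$ on $S_k$ whenever $|k-l|\le W$.

\begin{lem}\label{lem:orth}
The following hold as $k\to\infty$.
\begin{enumerate}
\item[(i)] Let $\Delta$ be a set of at least two types $(l,s)$ with $|l-k|\le W$.
Then
\[
\Bigl\|\mu_k\prod_{(l,s)\in\Delta}y_{l,s}\Bigr\|\le2^{-2k+O(\sqrt k)}.
\]
\item[(ii)] $\|(\mu_{k+1}-\mu_k)y_{k,s}\|=O(k^52^{-k-c\sqrt k})$ for every $s$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (i) put $\nu=\mu_k$. In case (ii) put $\nu=\mu_{k+1}-\mu_k$ and
$\Delta=\{(k,s)\}$. The function to be estimated is $\sum_Jf_J$, where $J$ runs
over the sets consisting of one cell of each type in $\Delta$, and
$f_J=\nu\p_J$ with $\p_J=\prod_{j\in J}\p_j$. The number of such $J$ is
$2^{O(k)}$, and $\|f_J\|_1\le2$.

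We claim that $f_{J'}^**f_J$ and $f_J*f_{J'}^*$ have negligible $\ell_1$-norm
when $J\neq J'$. Choose $j\in J\setminus J'$, say of type $(l,s)$, and put
$q=q_j$ and $i=i(l)$. Let $Q$ be the product of the moduli $M_{l',s'}$ for
$(l',s')\in\Delta$ and of the primes $q_{j'}$ for
$j'\in(J\cup J')\setminus\{j\}$. Then $Q$ is prime to $q$, and
$qQ=2^{O(k^{5/4})}$. Put $\eta=Qv_i\in V$ and
\[
\sigma=\frac1q\sum_{t=0}^{q-1}\delta_{t\eta}.
\]
By (\ref{eq:shift}), multiplication by $\eta$ on either side changes every
coordinate of $\xi$ by a multiple of $Q$. It changes $\xi_i$ by exactly $Q$,
because matrices in $N^\pm$ have diagonal entries $1$. Therefore it preserves
$\p_{J'}$, and it preserves every factor of $\p_J$ except $h_q\circ\xi_i$. The
average of this last factor over $q$ consecutive translates by $\eta$ is $1/q$.
By (\ref{eq:inv}), translating $\nu$ by $t\eta$ with $|t|<q$ changes it by a
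negligible amount in $\ell_1$-norm. Since $1/q$ is negligible too, the four
functions
\[
\sigma*f_{J'}-f_{J'},\qquad f_{J'}*\sigma-f_{J'},\qquad
\sigma^**f_J,\qquad f_J*\sigma^*
\]
have negligible $\ell_1$-norm. Now
\[
f_{J'}^**f_J=(f_{J'}-\sigma*f_{J'})^**f_J+f_{J'}^**(\sigma^**f_J),
\]
and similarly for $f_J*f_{J'}^*$. This proves the claim. By (\ref{eq:cs}), the
norm $\|\sum_Jf_J\|$ exceeds $\max_J\|f_J\|$ by at most a negligible amount.

In case (i), the support of $\p_J$ is subject to two congruence conditions on
coordinates of $\xi$, modulo distinct primes $M,M'\geq2^{k-O(\sqrt k)}$. The sides
of $B_k$ are longer than $MM'$, so $\|f_J\|\le\|f_J\|_1\le4/(MM')$.

In case (ii), $J$ is a single cell $j=(D,R)$, and $\p_j$ is constant on each set
$D_t$. Summing the estimate in Proposition~\ref{prop:chain}(3) over $t\in R$
gives
\[
\|f_J\|\le2^{-c\sqrt k}\mu_k\bigl(D\cap\{\xi_{i(k)}\in R\}\bigr)
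\le\frac{2\cdot2^{-c\sqrt k}}{m_kM_{k,s}}\le2k^52^{-k-c\sqrt k}.\qedhere
\]
\end{proof}

Next we define $u$.

\begin{lem}\label{lem:u}
There are finitely supported functions $w_l$ on $G$ $(l\geq l_0)$ such that
\begin{itemize}
\item $w_l=1$ on $S_l\cup S_{l+1}$, and $w_l=0$ on $S_k$ if $|k-l|>W$;
\item $\|w_l\|_{\cA}=2^{O(\sqrt l)}$ and $\|w_lY_l\|_{\cA}=O(2^ll^{-2})$.
\end{itemize}
In particular, the series
\[
u=\sum_{l\geq l_0}2^{-l}w_lY_l
\]
converges in $\cA G$.
\end{lem}
\begin{proof}
Put $i=i(l)$ and $I=I(e_{l,i})=I(e_{l+1,i})$. Each of the $m_l$ sheets
$D\in\cP_l$ charged by $\mu_l$ is a two-sided translate of the amenable group
$H\ltimes V$, under which $\xi_i$ corresponds to a homomorphism. By
Lemma~\ref{lem:norms}, there is a finitely supported function $w_D$ on $D$ which
equals $1$ on $D\cap(S_l\cup S_{l+1})$ and satisfies
$\|w_D\,(\theta\circ\xi_i)\|_{\cA}\le2\|\theta\|_{\cA\IZ}$ for all
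$\theta\in\cA\IZ$. Put
\[
w_l=\sum_Dw_D\,(1_I\circ\xi_i).
\]
Then $w_l=1$ on $S_l\cup S_{l+1}$. If $|k-l|>W$, then $I(e_{k,i})$ is disjoint
from $I$ by Proposition~\ref{prop:chain}(2), so $w_l=0$ on $S_k$. Since
$\log|I|=O(l^{3/2})$, we have $\|w_l\|_{\cA}=O(m_ll^{3/2})$. Finally,
$w_ly_{l,s}$ is a sum of $m_lM_{l,s}\le2^{l+1}l^{-5}$ functions of the form
$w_D\,((1_I1_Rh_{q_j})\circ\xi_i)$, each of norm $O(l^{3/2}l^{5/4})$.
\end{proof}

The last ingredient is a function on a finite cube. Let $t=(t_{l,s})$ range over
the families of signs indexed by $|l|\le W$ and $1\le s\le4$, and put
$\bar t_l=\sum_st_{l,s}$.

\begin{lem}\label{lem:cube}
There is a real function $F$ on this cube such that
\begin{itemize}
\item if $F(t)\neq0$, then $2\bar t_{-1}+\bar t_0=0$ and $\bar t_l=0$ for all
$l\notin\{-1,0\}$;
\item $F(t)=\bar t_{-1}-2\bar t_0+F_0(t)$, where $F_0$ is a linear combination of
products of at least three distinct coordinates.
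\end{itemize}
\end{lem}
\begin{proof}
For $\epsilon=\pm1$, let $K_\epsilon$ be the set of $t$ such that
$\bar t_{-1}=2\epsilon$, $\bar t_0=-4\epsilon$, and $\bar t_l=0$ for the other
$l$. Then $K_{-1}=-K_1$ is non-empty. Let $P$ be the uniform probability of
$K_1$, and put $F=P^{-1}(1_{K_1}-1_{K_{-1}})$. The first assertion is clear. As
$F$ is odd, its expansion in products of distinct coordinates contains only terms
of odd degree. The coefficient of $t_{l,s}$ is twice the mean of $t_{l,s}$ over
$K_1$. By symmetry in $s$, this is half the value of $\bar t_l$ on $K_1$. It is
therefore $1$ for $l=-1$, $-2$ for $l=0$, and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $k_0=l_0+W$. For $k\geq k_0$, consider the map
$\mathbf y_k=(y_{k+l,s})_{|l|\le W,\,1\le s\le4}$ from $S_k$ to the cube, and
define a function supported on $S_k$ by
\[
f_k=2^k\mu_k\,F(\mathbf y_k)=2^k\mu_k\bigl(Y_{k-1}-2Y_k+F_0(\mathbf y_k)\bigr).
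\]
On $S_k$ we have
\begin{equation}\label{eq:uonS}
u=\sum_{|l-k|\le W}2^{-l}w_lY_l\quad\mbox{and}\quad w_{k-1}=w_k=1.
\end{equation}
At a point where $f_k\neq0$, Lemma~\ref{lem:cube} gives $2Y_{k-1}+Y_k=0$ and
$Y_l=0$ for the other $l$ in this sum. Hence
\begin{equation}\label{eq:disjoint}
f_k\,u=0\quad\mbox{for every }k\geq k_0.
\end{equation}

For $K\geq k_0$, consider the finitely supported function
\[
T_K=\sum_{k=k_0}^Kf_k+2^{K+1}\mu_{K+1}Y_K.
\]
The terms containing $Y_{K-1}$ cancel in the difference of two consecutive
$T_K$'s, and we are left with
\[
T_K-T_{K-1}=2^{K+1}(\mu_{K+1}-\mu_K)Y_K+2^K\mu_KF_0(\mathbf y_K).
\]
By Lemma~\ref{lem:orth}, the first term has operator norm
$O(K^52^{-c\sqrt K})$ and the second has operator norm $2^{-K+O(\sqrt K)}$. These
bounds are summable, so $\lambda(T_K)$ converges in norm to some
$T\in C^*_\lambda G$. By Proposition~\ref{prop:chain}(2), each $g\in G$ belongs to
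only finitely many $S_k$. Thus $\hat T(g)=\lim_KT_K(g)=\sum_kf_k(g)$, and
(\ref{eq:disjoint}) shows that $\hat T(g)u(g)=0$.

It remains to compute $\ip{T,u}=\lim_K\ip{\lambda(T_K),u}$. By
(\ref{eq:disjoint}), only the last term of $T_K$ contributes, and by
(\ref{eq:uonS}),
\[
\ip{\lambda(T_K),u}=\sum_{|l-K-1|\le W}2^{K+1-l}\sum_{s,s'=1}^4
\ip{\lambda(\mu_{K+1}\,y_{K,s}\,y_{l,s'}),w_l}.
\]
If $(l,s')\neq(K,s)$, the pairing on the right is at most $2^{-2K+O(\sqrt K)}$ in
absolute value, by Lemma~\ref{lem:orth}(i) and the bound on $\|w_l\|_{\cA}$. If
$(l,s')=(K,s)$, it equals $1$, because $y_{K,s}^2=w_K=1$ on $S_{K+1}$. There are
four terms of the second kind, each with weight $2$. Therefore
\[
\ip{T,u}=8.
\]

For a finitely supported $\psi$, we have
$\ip{T,\psi u}=\sum_g\hat T(g)\psi(g)u(g)=0$. By density, $T$ annihilates the
closure of $u\cdot\cA G$, which therefore does not contain $u$. Now let $G$ be a
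closed subgroup of a locally compact group $G'$. By Herz's restriction theorem
(\cite{herz}), restriction is a contractive surjection $\cA G'\to\cA G$. If
$u'\in\cA G'$ extends $u$, it follows that $u'$ is not in the closure of
$u'\cdot\cA G'$. Finally, $G$ is a subgroup of $\SL(n,\IZ)$ for every $n\geq4$.
\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{sec:b}
Let $T$ and $u$ be as in Theorem~\ref{thmA}. We view $T$ as an element of
$\cL\G\subset M$, and extend $u$ by zero to an element of $\cA\G$. Let
$Z=\{g\in\G:\hat T(g)\neq0\}$, so that $u$ vanishes on $Z$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\cX$ be the weak$^*$ closed linear span of the elements $f\lambda(g)$ with
$f\in L^\infty(X)$ and $g\in Z$. It is an $L^\infty(X)$-bimodule. The partial sums
of the Fourier series of $T$ belong to $\cX$ and converge to $T$ in
$\|\cdot\|_2$. On the other hand, let $E\colon M\to\cL\G$ be the trace-preserving
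conditional expectation. The normal functional $\omega(x)=\ip{E(x),u}$ satisfies
\[
\omega(f\lambda(g))=u(g)\int_Xf=0\qquad(g\in Z).
\]
So $\omega$ vanishes on $\cX$, whereas $\omega(T)=\ip{T,u}\neq0$. Thus
$T\notin\cX$, and $\cX$ is not $\|\cdot\|_2$-closed in $M$.

Since the action is free, $L^2(M)$ is the $L^2$-space of the orbit equivalence
relation. The elements of $M$ supported on a given Borel subset of this relation
form a $\|\cdot\|_2$-closed subspace of $M$. Hence $\cX$ is not of this form.
\end{proof}

\end{document}
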